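\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Div}{div}

\title[Stochastic heat equation with distributional drift]{Stochastic heat equation with distributional drift: well-posedness in law above the sharp threshold $-2$}
\author{Claude}
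\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic heat equation
$$\partial_tu=\Delta u+b(u)+\sqrt2\,\dot W$$
on the circle, where $\dot W$ is space-time white noise and $b$ is a distribution in the Hölder--Besov space $C^\alpha(\R)$. Weak existence and uniqueness were known for $\alpha>-\frac32$, by work of Athreya, Butkovsky, Lê and Mytnik \cite{ABLM} and of Butkovsky and Mytnik \cite{BM}. We show that the equation is well posed in law for every $\alpha>-2$. From any initial condition with the Sobolev regularity of a Brownian path, all smooth approximations of $b$ lead to the same Markov process. This process is characterized by its Kolmogorov equation, and its transition probabilities are Hölder continuous in total variation with respect to the drift and the initial condition. The exponent is sharp: for $\alpha\le-2$ the approximation statement fails even for $b=0$. The proof combines a reflection coupling in a negative Sobolev norm with a local integration by parts.
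\end{abstract}
\maketitle

\section{Introduction}

On $\T=\R/\mathbb Z$ we study the stochastic heat equation (SHE)
\begin{equation}\label{she}
\partial_tu=\Delta u+b(u)+\sqrt2\,\dot W,\qquad u(0)=u_0,
\end{equation}
with a drift $b$ in $C^\alpha=B^\alpha_{\infty,\infty}(\R)$. For $\alpha\in(-2,-1)$ put $\theta=\alpha+2$. Then $C^\alpha$ consists of the distributions
$$
b=F-F'',\qquad \|b\|_{C^\alpha}:=\|F\|_\infty+[F]_\theta<\infty,\qquad [F]_\theta=\sup_{x\ne y}\frac{|F(x)-F(y)|}{|x-y|^\theta}.
$$
We call a function on $\R$ \emph{smooth} if it is bounded together with all its derivatives. A \emph{smooth approximation} of $b$ is a sequence of smooth $b_n=F_n-F_n''$, bounded in $C^\alpha$, such that $F_n\to F$ uniformly. For such a bounded sequence, the last condition is equivalent to $b_n\to b$ in $C^{\alpha'}$ for all $\alpha'<\alpha$.

Our main result is as follows.

\begin{theorem}\label{main}
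Let $b\in C^\alpha$, and assume that
\begin{equation}\label{range}
-2<\alpha<-1,\qquad -\frac{1+\alpha}2<s<\frac12 .
\end{equation}
\begin{enumerate}
\item For each $u_0\in H^s(\T)$ there is a law $\mathbf P^b_{u_0}$ on $C([0,\infty);L^2(\T))$ with the following property. For every smooth approximation $(b_n)$ of $b$, the solutions of \eqref{she} with drift $b_n$ converge in law to $\mathbf P^b_{u_0}$, and their finite-dimensional distributions converge in total variation.
\item The laws $(\mathbf P^b_{u_0})_{u_0\in H^s}$ form the only Feller Markov family that solves the Kolmogorov equation of \eqref{she}, in the sense of Definition~\ref{def}.
\item There is $\eta=\eta(\alpha,s)>0$ such that, for all $t,M>0$, the transition kernels satisfy
$$
\|P^b_t(u_0,\cdot)-P^{\hat b}_t(\hat u_0,\cdot)\|_{\TV}\le C_{t,M}\big(\|b-\hat b\|_{C^\alpha}+\|u_0-\hat u_0\|_{H^{-1}}\big)^\eta
$$
whenever the $C^\alpha$ norms of $b,\hat b$ and the $H^s$ norms of $u_0,\hat u_0$ are at most $M$.
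\end{enumerate}
\end{theorem}

For every $\alpha$, the admissible initial conditions include all $\frac12$-Hölder functions, all functions of bounded variation and almost every Brownian loop. An example of an admissible drift is $b=-V'$, where $V$ is a sample of periodic white noise on $\R$. Equation \eqref{she} then describes an elastic string in a white noise potential, and $b\in C^\alpha$ only for $\alpha<-\frac32$.

Theorem~\ref{main} is a statement about laws, and we do not address pathwise uniqueness. We identify the limit through its Kolmogorov equation. We do not claim that the regularized drifts $b_n(u)$, evaluated along the limit process, converge as in the definition of solution used in \cite{ABLM,BM}.

\subsection{SHE with irregular drift}
For a diffusion $dX=b(X)dt+dB$ there are two different thresholds. The general theory, which allows vector-valued and time-dependent drifts, works for regularity above $-\frac12$ \cite{FIR}. Below that value one has to prescribe additional data besides $b$ \cite{DD}. An autonomous scalar drift, however, can be removed by a scale function, and this works for all $\alpha>-1$ \cite{FRW}. No scale function is available for \eqref{she}. The results closest to ours are the following.

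\begin{enumerate}
\item Gyöngy and Pardoux \cite{GP} proved strong well-posedness for bounded measurable $b$.
\item Bounebache and Zambotti \cite{BZ} used Dirichlet forms to construct a solution when $b$ is the derivative of a function of bounded variation. In that case the Gibbs weight is bounded above and below.
\item Athreya, Butkovsky, Lê and Mytnik \cite{ABLM} used stochastic sewing to prove strong well-posedness for $\alpha>-1$ and for finite measures. They also proved weak existence for $\alpha>-\frac32$.
\item Butkovsky and Mytnik \cite{BM} combined stochastic sewing with generalized couplings to prove weak uniqueness for $\alpha>-\frac32$.
\end{enumerate}
The last two papers allow bounded measurable initial data and also treat the real line. Their solutions are limits of smooth approximations, so they agree with ours when both theories apply. To our knowledge, neither existence nor uniqueness was known for general $b\in C^\alpha$ with $\alpha\le-\frac32$.

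Our starting point is a paper on a different question. Han \cite{Han} proved weak uniqueness for the SHE with a nondegenerate $\beta$-Hölder \emph{diffusion} coefficient, $\beta>\frac23$; see \cite{Han2} for the later extension to all $\beta>0$. He compares a solution with that of a smoothed equation, reflects part of the noise along their difference, and applies Itô's formula to a concave function of a negative Sobolev distance. Reflection coupling goes back to Lindvall and Rogers \cite{LR}. See \cite{PW,Eb} for its use in gradient and contraction estimates, and \cite{Wang} for SPDEs.

\subsection{Complements: sharpness and an endpoint example}
The condition $\alpha>-2$ cannot be relaxed.

\begin{theorem}[Sharpness]\label{sharp}
There are smooth drifts $b_n$, bounded in $C^{-2}$ and converging to $0$ in $C^\alpha$ for every $\alpha<-2$, and there is $u_0\in\bigcap_{s<1/2}H^s$, such that the corresponding solutions at time $1$ do not converge in law to the solution with zero drift.
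\end{theorem}

Some individual drifts in $C^{-2}$ can still be treated. The drift $b=-c\delta_0'$ corresponds to a Brownian loop weighted by $e^{-cL^0}$, where $L^0$ is its local time at zero. By \emph{Brownian loop measure} we mean the distribution of $a+\beta$, where $a$ has Lebesgue distribution and $\beta$ is an independent standard Brownian bridge.

\begin{theorem}[Pinning by local time]\label{pin}
Let $c\in\R$, let $\rho$ be a smooth compactly supported probability density, and put $\rho_n=n\rho(n\,\cdot)$. Suppose that $u_0$ is independent of the noise and that its law is absolutely continuous with respect to Brownian loop measure. Then the solutions of \eqref{she} with drift $-c\rho_n'$ converge in law in $C([0,\infty);L^2(\T))$, and the limit does not depend on $\rho$.
\end{theorem}

\subsection{Main ideas of the proof}
Write $b=F-V'$ with $V=F'$. Up to a bounded drift, \eqref{she} is the Langevin equation of a measure $e^{-U}\mu_0$. Here $\mu_0$ is a Brownian reference measure and $U(\phi)=\int_\T V(\phi(x))dx$. For $\alpha>-2$ the variable $U$ is well defined, and smooth approximations of the weight $e^{-U}$ converge in every $L^p(\mu_0)$ with $p<\infty$.

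This does not by itself give convergence of the dynamics. The weights are unbounded, and gradients of solutions of the Kolmogorov equation might concentrate where two weights differ. Such effects do occur for weighted Sobolev spaces \cite{Zh}. We exclude them with Han's coupling.

Let $\tilde b$ be a mollification of $b$ for which the potential $U$ changes by order $\eps$. The Lipschitz constant $K$ of $\tilde b$ is a large power of $1/\eps$. The ratio of the two weights is $1+O(\eps^{1/3})$ outside a set of measure $\exp(-c\eps^{-2/3})$. Synchronous coupling bounds gradients for the mollified equation by $e^{Kt}$, which is far too large to be used on this set. Reflection coupling in $H^{-1}$ bounds them by $CK^2$, uniformly in time and in the dimension. The exceptional set is then negligible, and we obtain a stability estimate in $L^p(\mu_0)$ with a constant linear in $p$.

To start from a given $u_0$, we show that after a short time the law of the solution is close in total variation to the law $\gamma_t$ of the linear equation, uniformly in the drift. As in Yau's relative entropy method \cite{Yau}, we use the tilted measure $e^{-U}\gamma_t$ as an approximate solution of the forward equation. The error still contains $V'$. We remove it by an exact integration by parts, performed separately on arcs of length $\sqrt t$.

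\subsubsection{Where the two thresholds come from}
The following heuristic is not used in the proofs. A drift of frequency $n$ and amplitude $n^{-\alpha}$ decorrelates along the solution in time $n^{-4}$. Its second order effect has size $n^{1-\alpha}n^{-\alpha}n^{-4}=n^{-2\alpha-3}$, which is small exactly when $\alpha>-\frac32$. For a gradient drift this term cancels at leading order, and working with the weight $e^{-U}$ builds in the cancellation. What remains is the fluctuation of $U$. Its variance under $\gamma_t$ is bounded by a multiple of $\int_0^tr^{\alpha/2}dr$, which is finite exactly when $\alpha>-2$.

\section{Preliminaries: Gaussian bounds and the solution class}

\subsection{Notation}
Let $H=L^2(\T)$, with norm $\|\cdot\|$, and let $\|\phi\|_{H^a}=\|(1-\Delta)^{a/2}\phi\|$. The real Fourier basis $(e_k)_{k\in\mathbb Z}$ satisfies $-\Delta e_k=\lambda_ke_k$, where $\lambda_k=4\pi^2k^2$. We write $\phi_k=\langle\phi,e_k\rangle$, and $\Pi_N$ is the projection onto $H_N=\operatorname{span}\{e_k:|k|\le N\}$.

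The gradient in $H$ is denoted by $D$, and $\mathcal C$ is the set of functions $G\circ\Pi_N$ with $N\ge1$ and $G\in C_b^\infty(H_N)$. We write $\|g\|_{\BL}$ for the larger of $\|g\|_\infty$ and the Lipschitz constant of $g$ with respect to the $H^{-1}$ norm. We put $\|\nu\|_{\TV}=\sup_{|f|\le1}|\nu(f)|$.

To a pair $(F,V)$ of smooth functions and an arc $I\subset\T$ we associate
$$
b=F-V',\qquad U_I(\phi)=\int_IV(\phi(x))\,dx,\qquad U=U_\T .
$$
Section~\ref{s4} allows general pairs, which are needed in Section~\ref{s7}. In Sections~\ref{s5} and~\ref{s6} we take $V=F'$. For smooth $b$, equation \eqref{she} has a unique mild solution. At each time it is the limit in probability of the Galerkin approximations
\begin{equation}\label{gal}
du^N=(\Delta u^N+\Pi_Nb(u^N))\,dt+\sqrt2\,\Pi_NdW,\qquad u^N(0)=\Pi_Nu_0 .
\end{equation}
We denote the two semigroups by $P^b_t$ and $P^{b,N}_t$.

Let $S_t=e^{t\Delta}$ and $Z_t=\sqrt2\int_0^tS_{t-r}dW_r$. The covariance $Q_t$ of $Z_t$ has eigenvalues $q_k=(1-e^{-2\lambda_kt})/\lambda_k$, with $q_0=2t$. For $t\le1$ the pointwise variance is $\sigma_t^2=\sum_kq_k\asymp\sqrt t$. The linear equation has kernel $\gamma^\phi_t=N(S_t\phi,Q_t)$. By Pinsker's inequality,
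\begin{equation}\label{freeTV}
\|\gamma_t^\phi-\gamma_t^\psi\|_{\TV}\le\|Q_t^{-1/2}S_t(\phi-\psi)\|\le Ct^{-1}\|\phi-\psi\|_{H^{-1}},\qquad t\le1 .
\end{equation}

\subsection{Gaussian bounds}
We use the Clark--Ocone formula \cite{Nu} in the following form. If $m\in H$, and $\Phi\in C^1(H)$ and its gradient grow at most polynomially, then
\begin{equation}\label{CO}
\Phi(m+Z_t)-\E\Phi(m+Z_t)=\sqrt2\int_0^t\big\langle S_{t-r}\E[D\Phi(m+Z_t)\mid\mathcal F_r],dW_r\big\rangle .
\end{equation}
In particular $\Var\Phi\le\E\|Q_t^{1/2}D\Phi\|^2$. We also use that the $L^p$ norms, $1\le p<\infty$, are all equivalent on Gaussian polynomials of degree at most two. Let $\mathcal G_\sigma$ denote convolution with $N(0,\sigma^2)$ on $\R$.

\begin{lemma}\label{gauss}
Let $\theta\in(0,1)$, let $F$ be smooth and let $V=F'$.
\begin{enumerate}
\item Let $\vartheta$ be a polynomial of degree at most two in a Gaussian family containing a standard normal variable $\xi$. For $k\in\{1,2\}$, $y\in\R$ and $\sigma>0$,
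$$|\E[F^{(k)}(y+\sigma\xi)\vartheta]|\le C[F]_\theta\,\sigma^{\theta-k}\|\vartheta\|_{L^2}.$$
\item For $t\le1$, $m\in H$ and $a\in\R$, the variable $U_I=U_I(m+Z_t)$ satisfies
$$
|\E U_I|\le C[F]_\theta|I|\,t^{(\theta-1)/4},\qquad \E e^{a(U_I-\E U_I)}\le\exp\big(Ca^2[F]_\theta^2|I|\,t^{\theta/2}\big).
$$
\end{enumerate}
The constants depend only on $\theta$.
\end{lemma}

\begin{proof}
In terms of Hermite polynomials, $\E[\vartheta\mid\xi]=\sum_{j\le2}c_j\mathrm{He}_j(\xi)$ with $|c_j|\le\|\vartheta\|_{L^2}$. Part (1) follows from
$$
\E[F^{(k)}(y+\sigma\xi)\mathrm{He}_j(\xi)]=\sigma^{-k}\E[(F(y+\sigma\xi)-F(y))\mathrm{He}_{j+k}(\xi)].
$$
Taking $\vartheta=1$ and $k=1$ gives the bound on $\E U_I$.

We have $DU_I(\phi)=\mathbf 1_IV'(\phi)$, and given $\mathcal F_r$ the variable $Z_t(x)$ is Gaussian with variance $\sigma_{t-r}^2$. By \eqref{CO}, $U_I-\E U_I$ is the terminal value of a continuous martingale whose quadratic variation is at most
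\begin{equation}\label{QV}
2|I|\int_0^t\|\mathcal G_{\sigma_r}V'\|_\infty^2\,dr .
\end{equation}
By part (1), the integrand is at most $C[F]_\theta^2r^{\theta/2-1}$. The exponential bound follows.
\end{proof}

Let $\varpi$ be the convolution of the $N(0,2)$ density with $\frac12e^{-|\cdot|}$. It is smooth and satisfies $|\varpi'|\le\varpi$. Our reference measure $\mu_0$ is the law on $H$ with independent coordinates such that $\phi_0$ has density $\varpi$ and $\phi_k\sim N(0,\lambda_k^{-1})$ for $k\ne0$. For $s<\frac12$ it is carried by $H^s$ and has full support there.

The measure $\mu_0$ is a mixture of the measures $N(m,Q_1)$. Hence Lemma~\ref{gauss} gives, for $V=F'$,
\begin{equation}\label{expU}
\int e^{|U|}d\mu_0\le2\exp\big(C[F]_\theta+C[F]_\theta^2\big).
\end{equation}

\begin{lemma}[Change of initial law]\label{transfer}
Let $0<s<\frac12$, $\|\phi\|_{H^s}\le M$, $\tau\in(0,1]$ and $p_\tau=8\tau^{s-1}$. Then $\gamma^\phi_\tau(h)\le C_M\|h\|_{L^{p_\tau}(\mu_0)}$ for every Borel function $h\ge0$.
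\end{lemma}

\begin{proof}
The squared $L^2(\mu_0)$ norm of $d\gamma_\tau^\phi/d\mu_0$ is a product over the modes. Since $\varpi(a)\ge\varpi(0)e^{-|a|}$, the zero mode contributes at most $C_M\tau^{-1/2}$. A mode $k\ne0$ contributes
$$
(1-e^{-4\lambda_k\tau})^{-1/2}\exp\Big(\frac{\lambda_ke^{-2\lambda_k\tau}\phi_k^2}{1+e^{-2\lambda_k\tau}}\Big).
$$
The logarithm of the product is at most $C_M(\tau^{-1/2}+\tau^{s-1})\le C_Mp_\tau$. With $p=p_\tau$, the inequalities of Jensen and Cauchy--Schwarz give
\[
\gamma^\phi_\tau(h)\le\gamma_\tau^\phi(h^{p/2})^{2/p}\le\|d\gamma_\tau^\phi/d\mu_0\|_{L^2(\mu_0)}^{2/p}\|h\|_{L^p(\mu_0)}\le C_M\|h\|_{L^p(\mu_0)}.\qedhere
\]
\end{proof}

\subsection{The solution class}
For a smooth pair $(F,V)$ put
\begin{equation}\label{form}
\mu=e^{-U}\mu_0,\qquad B(\phi)=F(\phi)-\frac{\varpi'}{\varpi}(\phi_0),\qquad \mathcal E(w,\zeta)=\int\langle Dw,D\zeta-\zeta B\rangle\,d\mu .
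\end{equation}
Then $\|B\|\le\|F\|_\infty+1$. The logarithmic gradient of $\mu$ is $\Delta\phi+b(\phi)-B(\phi)$. Thus $\mathcal E(w,\zeta)=-\int\zeta Lw\,d\mu$ for $w,\zeta\in\mathcal C$, where $L$ is the generator of \eqref{she}. The same holds for \eqref{gal}, with $\mu_0$ replaced by its marginal on $H_N$, $U$ by its restriction to $H_N$, and $B$ by $\Pi_NB$.

Now let $b=F-F''\in C^\alpha$, and let $(b_n)$ be a smooth approximation. Then $[F_n-F]_{\theta/2}\to0$. By \eqref{expU} and linearity, the potentials $U_n$ converge in every $L^p(\mu_0)$, $p<\infty$. The limit $U$ depends only on $b$ and satisfies \eqref{expU}. So \eqref{form} still makes sense.

Integration by parts shows that $D$ is closable on $L^{3/2}(\mu_0)$. By Hölder's inequality $L^2(\mu)$ embeds in this space, so $D$ is closable on $L^2(\mu)$. Let $\mathcal W$ be the closure of $\mathcal C$ under the norm $(\int(w^2+\|Dw\|^2)d\mu)^{1/2}$.

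\begin{definition}\label{def}
Let $(\mathbf P_\phi)_{\phi\in H^s}$ be a time-homogeneous Markov family of laws on $C([0,\infty);H)$ with transition kernels $P_t$ on $H^s$. It is a \emph{Feller family solving the Kolmogorov equation of \eqref{she}} if the following holds for every $g\in\mathcal C$. Each $P_tg$ is continuous on $H^s$, and for all large $\lambda$ the function $w=\lambda\int_0^\infty e^{-\lambda t}P_tg\,dt$ belongs to $\mathcal W$ and satisfies
\begin{equation}\label{kol}
\lambda\int(w-g)\zeta\,d\mu+\mathcal E(w,\zeta)=0\qquad\text{for all }\zeta\in\mathcal C .
\end{equation}
\end{definition}

\section{The reflection coupling for the smoothed equation}

Following \cite{Han}, we reflect the noise in $L^2$ and measure the distance in a negative Sobolev norm. The Laplacian contracts a difference that sits at high frequencies, and the reflected noise handles one that sits at low frequencies. The concave function is of the type used in \cite{PW,Eb}.

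\begin{lemma}[Polynomial gradient bound]\label{refl}
Let $b$ be smooth and $K=1+\|b'\|_\infty$. For all $N$, all $t\ge0$ and all $\phi,\psi\in H_N$,
$$
|P^{b,N}_tg(\phi)-P^{b,N}_tg(\psi)|\le6K^2\|g\|_{\BL}\|\phi-\psi\|_{H^{-1}} .
$$
\end{lemma}

\begin{proof}
Let $u$ solve \eqref{gal} from $\phi$. Let $\hat u$ solve it from $\psi$ with the noise $(I-2e\otimes e)\Pi_NdW$, where $X=u-\hat u$ and $e=X/\|X\|$. The coefficients are locally Lipschitz as long as $X\ne0$. After $X$ hits zero we put $\hat u=u$. By Lévy's characterization, $\hat u$ has the law of the solution of \eqref{gal} from $\psi$.

Put $r=\|X\|_{H^{-1}}$ and $y=\|X\|/r$. The martingale part of $dX$ is $2\sqrt2\,e\,d\beta$, where $d\beta=\langle e,dW\rangle$. It is parallel to $X$, so it produces no Itô correction in $r$. Writing $\Delta=-(1-\Delta)+1$, we obtain before the coupling time
$$
dr=\frac1r\Big(-\|X\|^2+\big\langle X,X+\Pi_N(b(u)-b(\hat u))\big\rangle_{H^{-1}}\Big)dt+\frac{2\sqrt2}y\,d\beta .
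$$
The drift is at most $ry(K-y)$.

Let $\Phi(r)=\int_0^re^{-K^4x^2}dx$, so that $\Phi''=-2K^4r\Phi'$. The drift of $\Phi(r)$ is at most
$$
r\Phi'(r)\big(y(K-y)-8K^4y^{-2}\big).
$$
This is nonpositive for $y\ge K$. It is also nonpositive for $y<K$, because then $y(K-y)\le K^2\le K^4y^{-2}$. Since $\Phi$ is bounded, $\E\Phi(r_t)\le\Phi(r_0)\le r_0$.

Finally, $\Phi(r)\ge\frac13\min(r,K^{-2})\ge\frac13K^{-2}\min(r,1)$, and $|g(u_t)-g(\hat u_t)|\le2\|g\|_{\BL}\min(r_t,1)$.
\end{proof}

\section{Energy estimates and comparison with the smoothed equation}\label{s4}

In this section we consider smooth pairs $(F,V)$ such that
\begin{equation}\label{H1}
\|F\|_\infty\le M,\qquad\int e^{8|U|}d\mu_0\le M .
\end{equation}
Constants depend on $M$ but not on any norm of $V$. The words ``$N$ large'' mean that the integrals in \eqref{H1}, and in \eqref{H2} below, are at most $2M$ when the potentials are composed with $\Pi_N$. For given smooth pairs this holds for all sufficiently large $N$, by bounded convergence. On $H_N$ we keep the notation $\mu_0,\mu,B,\mathcal E$.

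\subsection{Solutions started from the reference measure}

\begin{lemma}\label{moments}
Assume \eqref{H1}. Let $u$ solve \eqref{she}, or \eqref{gal} with $N$ large, with initial law $\mu_0$. For $p\ge2$, $0\le r\le t$ and Borel $h$,
\begin{align}
\|h(u_t)\|_{L^p(\Omega)}&\le Ce^{Ct}\|h\|_{L^{4p}(\mu_0)},\label{m1}\\
\|u_t-u_r\|_{L^p(\Omega;H^{-1})}&\le Ce^{Ct}\sqrt{p(t-r)},\label{m2}\\
\|u_t-u_r\|_{L^p(\Omega;H)}&\le Ce^{Ct}\big((t-r)^{1/4}+\sqrt{p(t-r)}\big).\label{m3}
\end{align}
\end{lemma}

\begin{proof}
It is enough to treat \eqref{gal}. Indeed, \eqref{m2} and \eqref{m3} pass to the limit by Fatou's lemma, while \eqref{m1} passes to the limit for bounded continuous $h$ and then extends to Borel $h$.

Let $\mathbb Q$ be the stationary law of the diffusion obtained by removing $B$ from the drift. It is reversible, with marginal $\mu/\mu(H_N)$. By Girsanov's theorem and \eqref{H1}, the law of $u$ on $[0,t]$ has a density with respect to $\mathbb Q$ whose $L^2(\mathbb Q)$ norm is at most $Ce^{Ct}$. So the $L^p$ norm of a functional of $u|_{[0,t]}$ is at most $Ce^{Ct}$ times its $L^{2p}(\mathbb Q)$ norm. One more use of Cauchy--Schwarz gives \eqref{m1}.

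Under $\mathbb Q$, write the equation forwards and backwards in time and subtract, as in Lyons and Zheng \cite{LZ}. The drifts cancel, and
$$u_t-u_r=(\xi-\hat\xi)/\sqrt2,$$
where each of $\xi,\hat\xi$ has law $N(0,(t-r)\Pi_N)$. A centered Gaussian vector with covariance $\Sigma$ has $L^p$ norm at most $(\Tr\Sigma)^{1/2}+C(p\|\Sigma\|)^{1/2}$. Since $(1-\Delta)^{-1}$ has finite trace, this gives \eqref{m2}.

For \eqref{m3} let $k=\lceil(t-r)^{-1/2}\rceil$. By the same decomposition, $\Pi_k(u_t-u_r)$ contributes $C\sqrt{t-r}\,(\sqrt k+\sqrt p)$. By \eqref{m1}, each of $(1-\Pi_k)u_t$ and $(1-\Pi_k)u_r$ contributes $C(k^{-1/2}+\sqrt p/k)$.
\end{proof}

\subsection{The resolvent estimate}
Let $(F,V)$ and $(\tilde F,\tilde V)$ both satisfy \eqref{H1}, and suppose that for some $\eps\in(0,1]$,
\begin{equation}\label{H2}
\|F-\tilde F\|_\infty\le M\eps,\qquad\int e^{|U-\tilde U|/\eps}d\mu_0\le M,\qquad\|\tilde b'\|_\infty\le M\eps^{-M}.
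\end{equation}
Note that no bound on $b'$ is assumed. For $\lambda\ge1$ let $J=\lambda\int_0^\infty e^{-\lambda t}P_t^{b,N}dt$, and define $\tilde J$ in the same way from $\tilde b$.

\begin{lemma}\label{resolvent}
Assume \eqref{H1} and \eqref{H2}, and let $N$ be large. Let $\|g\|_{\BL}\le1$, $j\ge0$ and $h=\tilde J^jg$. Then
$$\|Jh-\tilde Jh\|_{L^p(\mu_0)}\le Cp\,\eps^{1/3}\qquad\text{for all }p\ge2,$$
where $C$ depends only on $M$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Put $w=Jh$, $\tilde w=\tilde Jh$ and $z=\tilde w-w$. The functions $h,w,\tilde w$ are bounded by $1$, and they are Lipschitz by Lemma~\ref{refl}. Since $\tilde w$ is an average of the functions $P^{\tilde b,N}_tg$, the same lemma gives
\begin{equation}\label{Gamma}
\|D\tilde w\|\le\Gamma:=C\eps^{-2M}.
\end{equation}
Both $w$ and $\tilde w$ satisfy their versions of \eqref{kol} on $H_N$, with $h$ in place of $g$, for all bounded Lipschitz $\zeta$. All integrals below are with respect to $\mu$.

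\textbf{Step 1: The residual.} Define
$$
\mathcal R(\zeta)=\lambda\int(\tilde w-h)\zeta+\mathcal E(\tilde w,\zeta)=\lambda\int z\zeta+\mathcal E(z,\zeta).
$$
From the first expression subtract the equation of $\tilde w$, which is written with $\tilde\mu=e^{U-\tilde U}\mu$ and $\tilde B$. With $\varrho=|e^{U-\tilde U}-1|+\eps$, this gives
\begin{equation}\label{res}
|\mathcal R(\zeta)|\le C\int\varrho\big[(\lambda+\|D\tilde w\|)|\zeta|+\|D\tilde w\|\|D\zeta\|\big].
\end{equation}

\textbf{Step 2: Two test functions.} Let
$$
n=\eps^{-1/3},\qquad E=e^{nz},\qquad\mathcal A=n^2\int\|Dz\|^2E,\qquad\mathcal B=\int\|D\tilde w\|^2E .
$$
Take $\zeta=nE$ in the second expression for $\mathcal R$. By \eqref{res} and Young's inequality,
\begin{equation}\label{t1}
\lambda\int nzE+\frac12\mathcal A\le C\int\big[1+\lambda n\varrho+(n\varrho)^2\|D\tilde w\|^2\big]E .
\end{equation}
Next take $\zeta=\tilde wE$ in the first expression. We get
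$$
\mathcal B\le C\int(1+\varrho)\big[\lambda+\|D\tilde w\|(1+n\|Dz\|)\big]E+C\int\varrho\|D\tilde w\|^2E .
$$
Young's inequality turns this into
\begin{equation}\label{t2}
\mathcal B\le C\mathcal A+C\int\big[\lambda(1+\varrho)+(\varrho+\varrho^2)\|D\tilde w\|^2\big]E .
\end{equation}

\textbf{Step 3: The exceptional set.} Let $c_0\in(0,1)$ be a small number, depending only on the constants in \eqref{t1} and \eqref{t2}. For small $\eps$, the set $\mathcal N=\{n\varrho>c_0\}$ is contained in $\{|U-\tilde U|>c_0/(4n)\}$. Hence $\mu_0(\mathcal N)\le2Me^{-c_0n^2/4}$ by \eqref{H2}.

On $\mathcal N$ we use \eqref{Gamma} and $E\le e^{2n}$. By Cauchy--Schwarz and \eqref{H1}, the contribution of $\mathcal N$ to the integrals on the right of \eqref{t1} and \eqref{t2} is at most
$$
C\lambda\Gamma^2e^{2n}\int_{\mathcal N}(n\varrho)^2\le C\lambda\,n^{12M+2}\exp\big(2n-c_0n^2/8\big)\le C'\lambda .
$$
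Here $C'$ may depend on $c_0$.

\textbf{Step 4: Absorption.} Outside $\mathcal N$ we have $\varrho\le n\varrho\le c_0$. For small $c_0$, \eqref{t2} therefore gives $\mathcal B\le C\mathcal A+C\lambda\int E+C'\lambda$. The right side of \eqref{t1} is at most $Cc_0^2\mathcal B+C\lambda\int E+C'\lambda$. For small $c_0$ the resulting multiple of $\mathcal A$ is absorbed on the left, and we obtain
$$\int(nz-C)e^{nz}\le C'.$$
Since $(x-C)e^x\ge e^x-e^C$ for all real $x$, the integral $\int e^{nz}$ is bounded. The same argument, with $E=e^{-nz}$ and $\zeta=-nE$, bounds $\int e^{-nz}$. Thus $\|z\|_{L^{2p}(\mu)}\le Cp/n$. Finally $\|z\|_{L^p(\mu_0)}\le C\|z\|_{L^{2p}(\mu)}$ by \eqref{H1}.
\end{proof}

\begin{corollary}[Stability in $L^p(\mu_0)$]\label{stab}
Assume \eqref{H1} and \eqref{H2}. For $0<t\le T$ and $p\ge2$,
$$\|P_t^bg-P_t^{\tilde b}g\|_{L^p(\mu_0)}\le C_{M,T}\,p\,\eps^{1/15}\|g\|_{\BL}.$$
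\end{corollary}

\begin{proof}
Assume that $\|g\|_{\BL}\le1$ and that $\eps$ is small. Work on $H_N$ with $N$ large. Let $m=\lceil\eps^{-4/15}\rceil$ and $\lambda=m/t$. Then $J^j=\E P^{b,N}_{T_j}$, where $T_j$ is a sum of $j$ independent exponential variables of rate $\lambda$. For the constant $C$ of Lemma~\ref{moments}, $\E e^{2CT_m}$ is bounded when $m$ is large. Also $\E|T_m-t|\le Tm^{-1/2}$. By \eqref{m2},
$$\|P^{b,N}_tg-J^mg\|_{L^p(\mu_0)}\le C\sqrt p\,m^{-1/4},$$
and the same holds for $\tilde b$. Next,
$$J^m-\tilde J^m=\sum_{j=0}^{m-1}J^j(J-\tilde J)\tilde J^{m-1-j}.$$
By \eqref{m1} and Lemma~\ref{resolvent}, $\|J^mg-\tilde J^mg\|_{L^p(\mu_0)}\le Cmp\,\eps^{1/3}$. Add these bounds and let $N\to\infty$.
\end{proof}

\section{Estimating the drift at short times}\label{s5}

In this section and the next, \eqref{range} holds and
$$\kappa=\frac{\theta+2s-1}4>0.$$
Note that $\kappa<\min(\theta/4,s/2)$. Let $b=F-F''$ be smooth with $\|b\|_{C^\alpha}\le M$. Constants depend only on $M,\alpha,s$. Fix $u_0\in H^s$ and put $R=1+\|u_0\|_{H^s}$.

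For $t\in(0,1]$ write $\gamma_t=\gamma_t^{u_0}$ and $\nu_t=e^{-U}\gamma_t/\gamma_t(e^{-U})$. Subtracting its mean from $U$ does not change $\nu_t$. So Lemma~\ref{gauss} gives
\begin{equation}\label{tilt}
\|d\nu_t/d\gamma_t-1\|_{L^2(\gamma_t)}\le Ct^{\theta/4}.
\end{equation}
The operator $\Lambda_t=Q_t^{-1}+\Delta$ has eigenvalues
$$\frac{\lambda_k}{e^{2\lambda_kt}-1}\le\frac{e^{-\lambda_kt}}{2t},$$
where the left side is read as $1/(2t)$ for $k=0$. For $\phi\in H$ put
$$
z=\phi-S_tu_0,\qquad v_t(\phi)=\Lambda_tz+\Delta S_tu_0,\qquad\Xi_t(\phi)=\langle DU(\phi),v_t(\phi)\rangle .
$$
The function $v_t(\phi)$ is smooth on $\T$. We shall see that $v_t$ is the velocity field of the curve $(\gamma_t)$, and that $\Xi_t$ measures the failure of $\nu_t$ to solve the forward equation.

\subsection{Integration by parts on short arcs}

\begin{lemma}\label{cov}
For $t\in(0,1]$ and $G\in\mathcal C$,
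$$
|\Cov_{\nu_t}(G,\Xi_t)|\le CRt^\kappa\Big(t^{-1}\|G\|_\infty+t^{-1/2}\nu_t(\|DG\|^2)^{1/2}\Big).
$$
\end{lemma}

\begin{proof}
We omit the index $t$. Expectations and $L^p$ norms refer to $\gamma$, that is, to $\phi=S_tu_0+Z_t$.

Let $n=\lceil2t^{-1/2}\rceil$ and $I_i=[\frac{i-1}n,\frac{i+1}n]$ for $1\le i\le n$. Choose a smooth partition of unity $(\chi_i)$ on $\T$ such that $\chi_i$ is supported in $I_i$ and $|\chi_i^{(j)}|\le Ct^{-j/2}$ for $j\le2$. Put
$$U_i=U_{I_i},\qquad a_i=e^{U_i}-1,\qquad\ell=t^{(1+\theta)/4}.$$
By Lemma~\ref{gauss}, for each $p<\infty$,
\begin{equation}\label{small}
\|U_i\|_{L^p}+\|a_i\|_{L^p}\le C_p\ell,\qquad\|a_i-U_i\|_{L^p}\le C_p\ell^2 .
\end{equation}

\textbf{Step 1: The identity.} The vector field $\chi_iv$ is affine in $\phi$ and takes values in smooth functions. Gaussian integration by parts gives $\E\langle D\Psi,\chi_iv\rangle=\E[\Psi\delta_i]$ for $\Psi\in C^1_b(H)$, where
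$$\delta_i=\langle z,Q^{-1}(\chi_iv)\rangle-\Tr(\chi_i\Lambda)$$
is a centered polynomial of degree two.

The gradient of $U-U_i$ vanishes on $I_i$, and $\chi_iv$ is supported there. Therefore
$$\langle D(e^{-U}a_i),\chi_iv\rangle=e^{-U}\langle DU,\chi_iv\rangle .$$
Take $\Psi=Ge^{-U}a_i$ and sum over $i$. We obtain
$$
\nu(G\Xi)=\nu\big(GY-\langle X,DG\rangle\big),\qquad X=\sum_ia_i\chi_iv,\qquad Y=\sum_ia_i\delta_i .
$$
The case $G=1$ shows that $\nu(\Xi)=\nu(Y)$. Hence
\begin{equation}\label{ibp}
\Cov_\nu(G,\Xi)=\Cov_\nu(G,Y)-\nu(\langle X,DG\rangle).
\end{equation}

\textbf{Step 2: Local bounds.} Let $y=(1-t\Delta)^{-1}Q^{-1}z\in H$, and set
$$\omega_i=\int_{I_i}\big(v^2+t|\partial_xv|^2+y^2\big)dx .$$
Each $\omega_i$ is a nonnegative polynomial of degree two, so $\|\omega_i\|_{L^p}\le C_p\E\omega_i$. We have $q_k\le2t$ and $q_k^{-1}\le\lambda_k+t^{-1}$. It follows that
\begin{equation}\label{omega}
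\sum_i\E\omega_i\le\frac Ct\sum_k\frac1{1+t\lambda_k}+C\sum_k(1+t\lambda_k)\lambda_k^2e^{-2\lambda_kt}\langle u_0,e_k\rangle^2\le CR^2t^{s-2}.
\end{equation}

We claim that for all real $c_1,\dots,c_n$ and all $\phi\in H$,
\begin{equation}\label{local}
\Big\|Q^{1/2}\sum_ic_iD\delta_i\Big\|^2\le\frac Ct\sum_ic_i^2\omega_i .
\end{equation}
Let $\chi=\sum_ic_i\chi_i$. Then
$$\sum_ic_iD\delta_i=Q^{-1}(\chi v)+\Lambda\big(\chi(1-t\Delta)y\big).$$
For the first term use $\|Q^{-1/2}(\chi v)\|^2\le\|\partial_x(\chi v)\|^2+t^{-1}\|\chi v\|^2$. For the second write
$$\chi(1-t\Delta)y=(1-t\Delta)(\chi y)+2t\,\partial_x(\chi'y)-t\chi''y .$$
The operators $Q^{1/2}\Lambda(1-t\Delta)$, $Q^{1/2}\Lambda\sqrt t\,\partial_x$ and $Q^{1/2}\Lambda$ have norm at most $Ct^{-1/2}$ on $H$. Moreover,
$$\chi^2+t|\chi'|^2+t^2|\chi''|^2\le C\sum_ic_i^2\mathbf 1_{I_i}.$$
This proves \eqref{local}. In particular, \eqref{CO} gives
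\begin{equation}\label{delta}
\E\delta_i^2\le Ct^{-1}\E\omega_i .
\end{equation}

\textbf{Step 3: The field $X$.} Pointwise, $\|X\|^2\le C\sum_ia_i^2\omega_i$. Note that $\ell^2t^{s-2}=t^{2\kappa-1}$. By \eqref{tilt}, \eqref{small}, \eqref{omega} and Hölder's inequality,
\begin{equation}\label{Xb}
\nu(\|X\|^2)\le CR^2t^{2\kappa-1}.
\end{equation}

\textbf{Step 4: The fluctuation of $Y$.} Let $Y_1=\sum_iU_i\delta_i$. By \eqref{small}, \eqref{omega} and \eqref{delta},
$$
\|Y-Y_1\|_{L^2}\le C\ell^2\sqrt n\Big(\sum_i\E\delta_i^2\Big)^{1/2}\le CR\ell^2t^{-3/4}t^{s/2-1}\le CRt^{2\kappa-1}.
$$
The last step uses $s<\frac12$.

We bound the variance of $Y_1$ by \eqref{CO}. Its gradient is
$$
DY_1=F''(\phi)\,\vartheta+\sum_iU_iD\delta_i,\qquad\vartheta(x)=\sum_i\mathbf 1_{I_i}(x)\delta_i .
$$
Lemma~\ref{gauss}(1), applied conditionally on $\mathcal F_r$, gives
$$\big|\E[F''(\phi(x))\vartheta(x)\mid\mathcal F_r]\big|^2\le C(t-r)^{\theta/2-1}\E[\vartheta(x)^2\mid\mathcal F_r].$$
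For the second part of $DY_1$ we use Jensen's inequality, the identity $2\int_0^tS_r^2dr=Q$, and \eqref{local} with $c_i=U_i$. The result is
$$
\Var Y_1\le Ct^{\theta/2}\sum_i|I_i|\,\E\delta_i^2+\frac Ct\sum_i\E[U_i^2\omega_i]\le\frac{C\ell^2}t\sum_i\E\omega_i\le CR^2t^{2\kappa-2}.
$$
Thus $\|Y-\E Y_1\|_{L^2}\le CRt^{\kappa-1}$. By \eqref{tilt},
$$|\Cov_\nu(G,Y)|\le2\|G\|_\infty\,\nu(|Y-\E Y_1|)\le CRt^{\kappa-1}\|G\|_\infty .$$
Insert this bound and \eqref{Xb} into \eqref{ibp}.
\end{proof}

\subsection{Comparison with the linear equation}

\begin{lemma}\label{short}
For $\tau\in(0,1]$,
$$\|P^b_\tau(u_0,\cdot)-\gamma_\tau^{u_0}\|_{\TV}\le C(1+\|u_0\|_{H^s})\tau^\kappa .$$
\end{lemma}

\begin{proof}
We may assume that $R\tau^\kappa\le1$. By Girsanov's theorem and Pinsker's inequality, removing the bounded term $F$ from the drift changes the law by at most $C\sqrt\tau$. So we work with the drift $-V'$. Let $P^N_t$ and $L$ be the semigroup and the generator of its Galerkin approximation.

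\textbf{Step 1: The forward equation.} Let $p_t$ be the Lebesgue density of the marginal of $\gamma_t$ on $H_N$, and put $v^N_t=\Pi_Nv_t$. On $H_N$,
$$Dp_t-p_t\Delta\phi=-p_tv^N_t,\qquad\partial_tp_t=-\Div(p_tv^N_t).$$
Since $L^*f=\Div(Df-f\Delta\phi+f\,\Pi_NDU)$, we get
$$
L^*(e^{-U}p_t)=-\Div(e^{-U}p_tv_t^N)=\partial_t(e^{-U}p_t)+\Xi_t^Ne^{-U}p_t,
$$
where $\Xi^N_t=\langle V'(\Pi_N\phi),v^N_t\rangle$. Let $\nu_t^N$ be the normalization of $e^{-U\circ\Pi_N}\gamma_t$. For a time-dependent test function $G_t$ on $H_N$, it follows that
\begin{equation}\label{flow}
\frac d{dt}\nu^N_t(G_t)=\nu_t^N\big((\partial_t+L)G_t\big)-\Cov_{\nu^N_t}(G_t,\Xi^N_t).
\end{equation}

Take $f\in\mathcal C$ with $|f|\le1$, and let $w_t=(P^N_{\tau-t}f)\circ\Pi_N\in\mathcal C$. We use \eqref{flow} for $G=w$ and for $G=w^2$. In these cases $(\partial_t+L)G$ equals $0$ and $2\|Dw\|^2$ respectively.

Integrate \eqref{flow} over $(0,\tau)$. We may replace $\nu^N_t,\Xi^N_t$ by $\nu_t,\Xi_t$ at the cost of an error $o(1)$ as $N\to\infty$. Indeed, for our fixed smooth $V$, the quantities $w$, $Dw$ and $U\circ\Pi_N$ are bounded uniformly in $N$. Also $|\Xi_t^N|\le\|V'\|_\infty\|v_t\|$, and $\gamma_t(\|v_t\|)\le CRt^{s/2-1}$ is integrable in $t$. So dominated convergence applies.

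\textbf{Step 2: The energy bound.} Put $\mathcal I=\int_0^\tau\nu_t(\|Dw_t\|^2)dt$. The choice $G=w^2$, Lemma~\ref{cov} and Cauchy--Schwarz give
$$2\mathcal I\le1+CR\tau^\kappa(1+\mathcal I^{1/2})+o(1).$$
Hence $\mathcal I\le C$ for large $N$. The choice $G=w$ now gives
$$|\nu_\tau(f)-P_\tau^Nf(\Pi_Nu_0)|\le CR\tau^\kappa(1+\mathcal I^{1/2})+o(1)\le CR\tau^\kappa+o(1).$$
Let $N\to\infty$ and use \eqref{tilt}. The supremum over these $f$ is the total variation distance.
\end{proof}

\section{Proof of well-posedness}\label{s6}

\subsection{Stability at each fixed time}

\begin{lemma}\label{holder}
There is $\eta=\eta(\alpha,s)>0$ with the following property. Let $b=F-F''$ and $\hat b=\hat F-\hat F''$ be smooth, with $C^\alpha$ norms at most $M$. Let $u_0,\hat u_0$ have $H^s$ norms at most $M$. Then, for $t>0$,
$$
\|P_t^b(u_0,\cdot)-P_t^{\hat b}(\hat u_0,\cdot)\|_{\TV}\le C_{t,M}\,d^\eta,\qquad d=\|F-\hat F\|_\infty+\|u_0-\hat u_0\|_{H^{-1}} .
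$$
\end{lemma}

\begin{proof}
We may assume that $d$ is small and positive.

\textbf{Step 1: A common smoothed equation.} Let $\tilde F=\mathcal G_dF$ and $\tilde b=\tilde F-\tilde F''$. Then $\|\tilde b\|_{C^\alpha}\le M$ and $\|\tilde b'\|_\infty\le Cd^{-3}$. Both $F-\tilde F$ and $\hat F-\tilde F$ are bounded by $Cd^\theta$. Since $[G]_{\theta/2}^2\le2\|G\|_\infty[G]_\theta$, their $\theta/2$-Hölder seminorms are at most $C\eps$, where $\eps=d^{\theta/2}$.

Apply \eqref{expU} to $8F$, $8\hat F$ and $8\tilde F$. Apply it also, with exponent $\theta/2$, to $(F-\tilde F)/\eps$ and $(\hat F-\tilde F)/\eps$. This verifies \eqref{H1} and \eqref{H2}, with a larger constant in place of $M$, both for $b,\tilde b$ and for $\hat b,\tilde b$. By Corollary~\ref{stab},
\begin{equation}\label{two}
\|P^b_rg-P^{\hat b}_rg\|_{L^p(\mu_0)}\le Cp\,d^{\theta/30}\|g\|_{\BL},\qquad 0<r\le t .
\end{equation}

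\textbf{Step 2: The two ends of the time interval.} Let $f$ be Borel with $|f|\le1$, and let $\tau<\min(1,t/2)$. Put
$$\sigma=\tau^{2/\kappa},\qquad r=t-\tau-\sigma,\qquad g(\phi)=\gamma_\sigma^\phi(f).$$
By \eqref{freeTV}, $\|g\|_{\BL}\le C/\sigma$. Write $P^b_t=P^b_\tau P^b_rP^b_\sigma$, and apply Lemma~\ref{short} to the first and the last factor. With $h(\phi)=1+\|\phi\|_{H^s}$, we get
$$
|P_t^bf(u_0)-\gamma_\tau^{u_0}(P_r^bg)|\le C\tau^\kappa+C\sigma^\kappa\gamma_\tau^{u_0}(P^b_rh).
$$
We have $\|h\|_{L^p(\mu_0)}\le Cp$. Hence Lemma~\ref{transfer} and \eqref{m1} give $\gamma_\tau^{u_0}(P^b_rh)\le Cp_\tau\le C/\tau$. The right side above is thus at most $C\tau^\kappa$. The same holds for $\hat b$ and $\hat u_0$.

By Lemma~\ref{transfer}, \eqref{two} and \eqref{freeTV},
$$
|\gamma_\tau^{u_0}(P_r^bg)-\gamma_\tau^{\hat u_0}(P_r^{\hat b}g)|\le C\tau^{-1}\sigma^{-1}d^{\theta/30}+C\tau^{-1}d .
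$$
The total error is at most $C(\tau^\kappa+\tau^{-1-2/\kappa}d^{\theta/30})$. Choose $\tau$ so that the two terms are equal.
\end{proof}

Let $(b_n)$ be a smooth approximation of $b\in C^\alpha$. By Lemma~\ref{holder}, the laws $P^{b_n}_t(u_0,\cdot)$ form a Cauchy sequence in total variation for every $u_0\in H^s$. Their limit $P^b_t(u_0,\cdot)$ is a probability kernel on $H^s$, and it does not depend on the approximation. Passing to the limit in Lemma~\ref{holder} along mollifications proves Theorem~\ref{main}(3).

\subsection{From fixed times to the path law}
For probability measures $\pi_n,\pi$ and kernels $P_n,P$ we have
$$\|\pi_n\otimes P_n-\pi\otimes P\|_{\TV}\le\|\pi_n-\pi\|_{\TV}+\int\|P_n(x,\cdot)-P(x,\cdot)\|_{\TV}\,\pi(dx).$$
By induction, the finite-dimensional distributions of the solutions converge in total variation to those built from the kernels $P^b_t$. Theorem~\ref{main}(1) and the Markov property of the limit therefore follow from the next lemma.

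\begin{lemma}\label{tight}
For $u_0\in H^s$ and $T>0$, the solutions with drifts $b_n$ are tight in $C([0,T];H)$.
\end{lemma}

\begin{proof}
The one-time marginals converge, so we only need to control the modulus of continuity. Write $u$ for the solution with drift $b_n$. All bounds below are uniform in $n$.

Let $\tau\in(0,1]$, and let $A$ be a nonnegative functional of the path. Let $\mathbf P_{\mu_0}$ be the law of the solution started from $\mu_0$. The Markov property and Lemmas~\ref{short} and~\ref{transfer} give
\begin{equation}\label{pathtransfer}
\E[1\wedge A(u_{\tau+\cdot})]\le C\tau^\kappa+C\|A\|_{L^{p_\tau}(\mathbf P_{\mu_0})}.
\end{equation}
Take $A(u)=\sup_{t\le\tau}\|u_t-u_0\|$ and $p=p_\tau\ge8$. Dyadic chaining and \eqref{m3} bound the last norm by
$$C\sum_{j\ge0}2^{j/p}\Big((2^{-j}\tau)^{1/4}+\sqrt{p2^{-j}\tau}\Big)\le C\tau^{s/2}.$$
Hence $\E[1\wedge\sup_{\tau\le t\le2\tau}\|u_t-u_\tau\|]\le C\tau^\kappa$. We sum over dyadic scales and use the continuity of $u$ at $0$. This gives
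$$\E\Big[1\wedge\sup_{t\le\tau}\|u_t-u_0\|\Big]\le C\tau^\kappa .$$

Now let $A$ in \eqref{pathtransfer} be the modulus of continuity on $[0,T]$ at scale $\delta$. For fixed $\tau$, its norm tends to zero as $\delta\to0$, by \eqref{m3} and Kolmogorov's criterion. Letting first $\delta\to0$ and then $\tau\to0$ completes the proof.
\end{proof}

\subsection{The Kolmogorov equation}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
The Feller property follows from part (3). Fix $g\in\mathcal C$ and $\lambda\ge1$, and let $w=\lambda\int_0^\infty e^{-\lambda t}P^b_tg\,dt$.

Use the approximation $F_n=\mathcal G_{1/n}F$, and put $\eps_n=n^{-\theta/2}$. By \eqref{expU} with exponent $\theta/2$, $\int e^{|U-U_n|/\eps_n}d\mu_0\le C$. Define
$$w_n=\lambda\int_0^\infty e^{-\lambda t}(P_t^{b_n,N}g)\circ\Pi_N\,dt,\qquad\mu_n=e^{-U_n\circ\Pi_N}\mu_0 .$$
Choose $N=N(n)\ge n$ so large that $\int e^{|U_n-U_n\circ\Pi_N|/\eps_n}d\mu_0\le2$ and $w_n\to w$ in $\mu_0$-measure.

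By Lemma~\ref{refl}, $w_n$ is a bounded Lipschitz function of finitely many coordinates, with $\|Dw_n\|\le Cn^6$. In particular $w_n\in\mathcal W$. Let $\zeta=w_n$, or let $\zeta\in\mathcal C$ be fixed and $n$ large. Then
\begin{equation}\label{koln}
\int\big[\lambda(w_n-g)\zeta+\langle Dw_n,D\zeta-\zeta B_n\rangle\big]d\mu_n=0,
\end{equation}
where $B_n=\Pi_NF_n(\Pi_N\phi)-(\varpi'/\varpi)(\phi_0)$ converges boundedly and pointwise to $B$.

The choice $\zeta=w_n$ gives $\int\|Dw_n\|^2d\mu_n\le C$. We have $d\mu/d\mu_n\le e^2$ outside a set of $\mu$-measure at most $Ce^{-1/(2\eps_n)}$. Therefore
$$\int\|Dw_n\|^2d\mu\le C+Cn^{12}e^{-1/(2\eps_n)}\le C .$$
It follows that $w\in\mathcal W$ and that $w_n\to w$ weakly in $\mathcal W$. Since $d\mu_n/d\mu\to1$ in $L^2(\mu)$, we can pass to the limit in \eqref{koln}. This gives \eqref{kol}.

For uniqueness, note that $\lambda\int w\zeta\,d\mu+\mathcal E(w,\zeta)$ is bounded and coercive on $\mathcal W$ when $\lambda\ge(1+\|F\|_\infty)^2$. For such $\lambda$, equation \eqref{kol} determines $w$ almost everywhere. It then determines $w$ everywhere on $H^s$, because $w$ is continuous and $\mu$ has full support. By uniqueness of Laplace transforms and continuity of paths, $P_tg(\phi)$ is determined for all $t$, $\phi$ and $g\in\mathcal C$. This determines the kernels, and hence the Markov family.
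\end{proof}

\section{Proof of the two complements}\label{s7}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $a$ be a nonzero smooth $2\pi$-periodic function that vanishes on $[-1,1]$. Put
$$G_n(y)=n^{-1}a(y)\cos(ny),\qquad V_n=G_n'',\qquad b_n=-V_n' .$$
Since $\|G_n^{(k)}\|_\infty\le C_kn^{k-1}$, we have $\|b_n\|_{C^{-2}}\le C$ and $\|b_n\|_{C^{-3}}\le C/n$. By interpolation, $b_n\to0$ in $C^\alpha$ for every $\alpha<-2$.

We identify $\phi$ with $\phi+2\pi$. Let $\mathfrak m$ be defined like $\mu_0$, but with $\phi_0$ uniform on $\R/2\pi\mathbb Z$. Let $U_n=\int_\T V_n(\phi(x))dx$. The measure $e^{-U_n}\mathfrak m$ is invariant for $P_t^{b_n}$, by reversibility of \eqref{gal} and passage to the limit.

\textbf{Step 1: Uniform exponential moments.} The measure $\mathfrak m$ is a mixture of images of the measures $N(m,Q_1)$. Under each of these, $|\E U_n|\le\|\mathcal G_{\sigma_1}V_n\|_\infty\le C/n$. Also $\|\mathcal G_\sigma V_n'\|_\infty\le C\min(n^2,n^{-1}\sigma^{-3})$. So \eqref{QV} is at most
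$$C\int_0^1\min(n^4,n^{-2}r^{-3/2})\,dr\le C .$$
Hence $\sup_n\int e^{2|U_n|}d\mathfrak m<\infty$. Along a subsequence, $e^{-U_n}$ converges weakly in $L^2(\mathfrak m)$ to a function $h$.

\textbf{Step 2: Consequences of convergence.} Suppose that $P_1^{b_n}(\phi,\cdot)$ converges weakly to $\gamma_1^\phi$ for every $\phi\in\bigcap_{s<1/2}H^s$. This set has full $\mathfrak m$-measure. For bounded continuous periodic $f$ we then have $P_1^{b_n}f\to P_1^0f$ in $L^2(\mathfrak m)$. Invariance gives
$$\int(P^0_1f)\,h\,d\mathfrak m=\int fh\,d\mathfrak m .$$
The operator $P_1^0$ is a product of a heat operator on the circle and Ornstein--Uhlenbeck operators. It is symmetric on $L^2(\mathfrak m)$ and fixes only the constants. Thus $h$ is constant.

On the event $\{\sup|\phi|<1\}$, which has positive probability, all the $U_n$ vanish. Hence $h=1$. Since $V_n$ has mean zero over a period, $\int U_nd\mathfrak m=0$. Along the subsequence we therefore have
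$$\int(e^{-U_n}-1+U_n)\,d\mathfrak m\to0 .$$
This forces $U_n\to0$ in probability, and then in $L^2(\mathfrak m)$ by Step 1.

\textbf{Step 3: The contradiction.} Under $\mathfrak m$, the process $\phi(x)-\phi(0)$ is a standard Brownian bridge. Expanding $V_n$ in a Fourier series gives
$$
\int U_n^2d\mathfrak m=\sum_{k\ne0}|\widehat V_n(k)|^2\int_0^1e^{-k^2x(1-x)/2}dx\ge c\sum_{k\ne0}\frac{|\widehat V_n(k)|^2}{k^2}=\frac c{2\pi}\int_0^{2\pi}|G_n'|^2 .
$$
The right side converges to $\frac c{4\pi}\int_0^{2\pi}a^2>0$. This contradicts Step 2.
\end{proof}

\subsection{Pinning by local time}

\begin{proof}[Proof of Theorem~\ref{pin}]
We apply Section~\ref{s4} to the pairs $(F,V)=(0,c\rho_n)$. Their potentials are $U_n=c\int\rho_n(y)L^ydy$, where $L^y$ is the occupation density of $\phi$ at level $y$. We claim that, for $p\ge2$ and $|y-y'|\le1$,
\begin{equation}\label{lt}
\|L^y\|_{L^p(\mu_0)}\le C\sqrt p,\qquad\|L^y-L^{y'}\|_{L^p(\mu_0)}\le Cp|y-y'|^{1/2}.
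\end{equation}

Consider first Brownian motion on $[0,\frac12]$, from any starting point. Both bounds then follow from Tanaka's formula and the Burkholder inequality with constant $C\sqrt p$. For the second bound one uses that, for $y<y'$, the martingale part of $L^y-L^{y'}$ has quadratic variation $4\int_y^{y'}L^xdx$.

Under $\mu_0$ we have $\phi=a+\beta$. With respect to Lebesgue measure times the law of the bridge, the pair $(a,\beta)$ has density
$$\varpi\Big(a+\int_\T\beta\Big)\le\varpi(a)\exp\Big|\int_\T\beta\Big| .$$
In particular $\mu_0$ is equivalent to Brownian loop measure. On $[0,\frac12]$ the bridge has a bounded density with respect to Brownian motion. Cauchy--Schwarz therefore transfers the bounds to $\phi|_{[0,1/2]}$, and rotation invariance handles the other half of $\T$. This proves \eqref{lt}.

The first bound in \eqref{lt} gives \eqref{H1} uniformly in $n$. The second gives $\|U_n-cL^0\|_{L^p(\mu_0)}\le Cpn^{-1/2}$. For $m\ge n$ and $n$ large, \eqref{H2} thus holds with $b=-c\rho_m'$, $\tilde b=-c\rho_n'$ and $\eps=C'n^{-1/2}$. This remains true if $\rho_m$ comes from another mollifier.

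Write $P^n_t$ for the semigroup with drift $-c\rho_n'$. By Corollary~\ref{stab}, $P^n_tg$ converges in $L^2(\mu_0)$ for every $g\in\mathcal C$, and the limit does not depend on $\rho$. By \eqref{m1} and the density of $\mathcal C$ in $L^8(\mu_0)$, the functions $P^n_th_n$ converge in $\mu_0$-measure whenever the $h_n$ are uniformly bounded and converge in $\mu_0$-measure. Iterating this statement gives convergence of the finite-dimensional distributions for every initial law that is absolutely continuous with respect to $\mu_0$.

For the initial law $\mu_0$, tightness follows from \eqref{m1}, \eqref{m3} and Kolmogorov's criterion. It extends to any absolutely continuous initial law by truncating the density.
\end{proof}

\end{document}
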